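\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\drm}{\,\mathrm{d}}
\newcommand{\euler}{\mathrm{e}}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{Two-sided Gaussian bounds and stability of heat kernels on arbitrary weighted graphs}
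\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Gaussian upper and lower bounds for the heat kernel of an arbitrary connected weighted graph. No functional inequality, volume condition or degree bound is assumed. The bounds are expressed by a canonical increasing family of metrics $\rho_t$. They have the same constant in the exponent, with $\rho_t$ in the upper and $\rho_{2t}$ in the lower bound. We also show that, apart from on-diagonal and polynomial terms, Davies' method always gives the true exponent up to the factor $4/3$, which is optimal. The key is a form of Aronson's theorem that holds on every graph: changing the edge weights by a factor of at most $K$ changes the logarithm of the normalized heat kernel by a factor of at most $K$. This inequality is sharp and extends to all regular Dirichlet forms. On graphs with controlled weights, the logarithm of the heat kernel is invariant under rough isometries up to a bounded factor, both on and off the diagonal.
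\end{abstract}

\section{Introduction}

Building on the work of Nash \cite{Nas58}, Aronson \cite{Aro67} proved that the heat kernel of a uniformly elliptic operator on $\RR^n$ lies between two Gaussians. This can be read in two ways: the off-diagonal decay is governed by a metric, and it is stable under bounded changes of the coefficients. Both statements extend to manifolds and graphs with volume doubling and Poincar\'e inequalities \cite{Gri91,Sal92,Del99,BC16}, and they have sub-Gaussian counterparts \cite{BB04}. In these works lower bounds and stability come together with a Harnack inequality, which is a strong restriction on the space. Without such a restriction, diffusions still obey Varadhan's short-time formula \cite{Var67,Nor97a,HR03}. On graphs this formula fails \cite{KLM16}.

For graphs with unbounded geometry the theory has concentrated on upper bounds. Davies \cite{Dav93} and Pang \cite{Pan93} found the function $\zeta$ which replaces the Gaussian exponent, and Bauer, Hua and Yau \cite{BHY17} combined it with intrinsic metrics. Keller and Rose \cite{KR22} derived Gaussian upper bounds with this exponent from Sobolev inequalities and volume doubling on large balls. Characterizations of such bounds followed in \cite{KR24,Ros24}, and for averaged semigroups in \cite{Ros26}.

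The exponent in these results is sharp in the sense that it is attained on $\ZZ$. On a given graph it depends on the choice of an intrinsic metric, and every choice may be far from the truth, as on the Sierpi\'nski graph. The problem of finding the optimal Gaussian term is discussed in the survey \cite{Ros25}. So both readings of Aronson's theorem raise a question. Which distance governs the heat kernel of a general graph from above \emph{and} from below? How much of the heat kernel survives a bounded change of the weights?

We answer both questions, at the level of the exponent, for all weighted graphs.

\subsection{The set-up}

We use the framework of \cite{KLW21}. Let $X$ be a countable set with at least two elements and $m\colon X\to(0,\infty)$. A \emph{graph} over $(X,m)$ is a symmetric function $b\colon X\times X\to[0,\infty)$ with zero diagonal and $\deg(x):=\sum_y b(x,y)<\infty$. We put $\Deg:=\deg/m$ and write $x\sim y$ if $b(x,y)>0$. All graphs are connected, but they need not be locally finite. Norms and inner products are those of $\ell^2(X,m)$. With $\nabla_{xy}\varphi:=\varphi(x)-\varphi(y)$, let
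\[
\cE(\varphi,\psi):=\sum_{\{x,y\}}b(x,y)\nabla_{xy}\varphi\,\nabla_{xy}\psi,\qquad \cE(\varphi):=\cE(\varphi,\varphi).
\]
Here $\sum_{\{x,y\}}$ runs over unoriented edges, while $\sum_{x,y}$ runs over ordered pairs. Let $\Delta$ be the operator associated with the closure of $\cE$ on the finitely supported functions, $P_t:=\euler^{-t\Delta}$, and $p_t(x,y)$ the kernel of $P_t$ with respect to $m$. For finite $\Omega\subset X$, we write $\Delta_\Omega$ and $P^\Omega_t$ for the Dirichlet restriction and its semigroup. The kernel of $P_t^\Omega$ increases to $p_t$ as $\Omega$ exhausts $X$.

A \emph{profile} is a function $f\geq0$ with $\|f\|=1$. For profiles $f,g$ we set
\[
k_t(f,g):=\langle f,P_tg\rangle ,
\]
which lies in $(0,1]$ for $t>0$. A vertex $x$ is identified with the profile $e_x:=m(x)^{-1/2}\mathbf 1_{\{x\}}$. This gives the \emph{normalized heat kernel}
\[
k_t(x,y)=\sqrt{m(x)m(y)}\,p_t(x,y).
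\]

For $r\in\RR$ and $a\geq0$, \emph{Davies' function} is
\begin{equation}\label{eq:zeta}
\zeta(r,a):=\sup_{\xi\in\RR}\big(r\xi-a(\cosh\xi-1)\big)\in[0,\infty].
\end{equation}
If $a>0$, the supremum is attained where $a\sinh\xi=r$, and it equals $r\arsinh(r/a)+a-\sqrt{a^2+r^2}$. A pseudo-metric $\rho$ is \emph{intrinsic} if $\sum_yb(x,y)\rho(x,y)^2\leq m(x)$ for all $x$. If its jump size $S:=\sup_{x\sim y}\rho(x,y)$ lies in $(0,\infty)$, the Gaussian exponent of \cite{BHY17,KR22} is $\zeta_S(\rho(x,y),t)$, where $\zeta_S(r,t):=\zeta(r/S,t/S^2)$.

We replace the pointwise condition on $\rho$ by a form bound.

\begin{definition}\label{def:metric}
For $\omega\colon X\to\RR$, let $\eta(\omega)\in[0,\infty]$ be the infimum of all $\lambda\geq0$ such that
\begin{equation}\label{eq:formbound}
\sum_{x,y}b(x,y)\big(\cosh(\nabla_{xy}\omega)-1\big)\varphi(x)\varphi(y)\leq\cE(\varphi)+\lambda\|\varphi\|^2
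\end{equation}
for all finitely supported $\varphi$. For $t>0$, define $\rho_t(x,y)\geq0$ by
\[
\frac{\rho_t(x,y)^2}{2t}:=\sup_{\omega}\big(\omega(y)-\omega(x)-t\eta(\omega)\big).
\]
\end{definition}

Thus $\rho_t$ is given by a concave maximization problem which involves only $b$ and $m$.

\subsection{Three forms of the results}

We state the results here for vertices. Versions for profiles are Theorems~\ref{thm:random}, \ref{thm:forms} and \ref{thm:main}. Let
\[
\gamma_x(t):=\big(1+t\Deg(x)\big)\wedge\frac1{k_t(x,x)}.
\]

\begin{theorem}[Two-sided Gaussian bounds]\label{thm:gauss}
Let $b$ be any graph over $(X,m)$.
\begin{enumerate}[(i)]
\item Each $\rho_t$ is a metric, and $t\mapsto\rho_t$ is non-decreasing. Every intrinsic metric $\rho$ with jump size $S\in(0,\infty)$ satisfies $\zeta_S(\rho,t)\leq\rho_t^2/2t$.
\item For all $x,y\in X$ and $t>0$,
\[
\frac{\sqrt{p_t(x,x)p_t(y,y)}}{\Gamma^2}\exp\Big(-\frac{\rho_{2t}(x,y)^2}{2t}\Big)
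\leq p_t(x,y)\leq
\frac{1}{\sqrt{m(x)m(y)}}\exp\Big(-\frac{\rho_t(x,y)^2}{2t}\Big),
\]
where $\Gamma=12\gamma_x(t)\gamma_y(t)\big(1+\rho_t(x,y)^2/2t\big)$.
\item The lower bound also holds with $\frac43\rho_t^2$ in place of $\rho_{2t}^2$. The constant $\frac43$ cannot be lowered.
\end{enumerate}
\end{theorem}

The two exponents agree whenever $\rho_t$ varies slowly, and monotonicity often forces this. If $\rho_t(x,y)$ changes by at most a factor $C$ over some range of times, however long, then $\rho_{2t}\leq(1+\varepsilon)\rho_t$ for all but $\ln C/\ln(1+\varepsilon)$ of the dyadic steps in that range. This is a substitute for Varadhan's formula on graphs.

The theorem also reduces the heat kernel to its diagonal. Put
\[
F:=\frac{\rho_t(x,y)^2}{2t}-\frac12\ln k_t(x,x)-\frac12\ln k_t(y,y).
\]
Since $k_t(x,y)^2\leq k_t(x,x)k_t(y,y)$, parts (ii) and (iii) give, on every graph,
\[
F/2\leq-\ln k_t(x,y)\leq5(F+1).
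\]
The prefactors in (ii) do not match, and we do not recover the volume term of \cite{KR22}, which reflects the Sobolev inequality assumed there. For averages over balls of radius $\sqrt t$, volume doubling at the two centers makes the prefactors match up to a polynomial in the exponent, see Corollary~\ref{cor:balls}.

The lower bound rests on the second result.

\begin{theorem}[Comparison]\label{thm:compare}
Let $b,b'$ be graphs over $(X,m)$ with $K^{-1}b\leq b'\leq Kb$. Then their normalized heat kernels satisfy, for all $x,y\in X$ and $t>0$,
\[
k_t(x,y)^K\leq k'_t(x,y)\leq k_t(x,y)^{1/K}.
\]
Both exponents are optimal, already on $\ZZ$.
\end{theorem}

Hence any upper or lower bound for one graph, whether Gaussian, sub-Gaussian or of any other shape, yields a bound for all uniformly elliptic perturbations. The lower bound survives unbounded random perturbations under first moment conditions (Theorem~\ref{thm:random}). For profiles, the inequality holds on every Riemannian manifold, and indeed for every regular Dirichlet form (Theorem~\ref{thm:forms}).

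Finer properties, such as the Liouville property, are unstable in this generality \cite{Lyo87}. The loss of a power is also natural on the diagonal. For instance, the polynomial rate of decay for a walk killed outside a cone depends on the covariance of its steps \cite{DW15}.

For the third result, we say that a graph has \emph{controlled weights} with constant $D\geq1$ if $\Deg\leq D$ and $b(x,y)\geq m(x)/D$ for $x\sim y$. This covers all graphs of bounded degree with standard weights. Let $d,d'$ denote combinatorial distances. As in \cite{CS95}, a map $\Phi\colon X\to X'$ is a \emph{rough isometry} with constant $D$ if every vertex of $X'$ is within distance $D$ of $\Phi(X)$ and
\[
D^{-1}d(x,y)-D\leq d'(\Phi x,\Phi y)\leq Dd(x,y)+D,\qquad D^{-1}\leq \frac{m'(\Phi x)}{m(x)}\leq D .
\]

\begin{theorem}[Rough isometries]\label{thm:rough}
Let $\Phi$ be a rough isometry between graphs $b$ over $(X,m)$ and $b'$ over $(X',m')$ with controlled weights, all with constant $D$. There is $K=K(D)$ such that for all $x,y\in X$ and $t\geq1$,
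\[
k_t(x,y)^K\leq k'_t(\Phi x,\Phi y)\leq k_t(x,y)^{1/K}.
\]
\end{theorem}

In particular, the order of growth of $-\ln k_t(x,x)$ at a single vertex is a rough isometry invariant, with no homogeneity assumption.

\begin{example}[Groups]
Pittet and Saloff-Coste \cite{PS00} proved that the on-diagonal decay on a finitely generated group is a quasi-isometry invariant. Theorem~\ref{thm:rough} gives invariance off the diagonal, on the logarithmic scale. It also applies to the Green function $G(x,y)=\int_0^\infty k_t(x,y)\drm t$ of a transient Cayley graph with $m=1$. There $k_t\leq Ct^{-3/2}$, see \cite{VSC92}, and $k_{t+s}\geq\euler^{-Ds}k_t$. So $M:=\sup_{t\geq1}k_t(x,y)$ satisfies $cM\leq G(x,y)\leq CM^{1/3}$, as one sees by splitting the integral at $M^{-2/3}$. Therefore the Green metric $-\ln(G(x,y)/G(y,y))$, cf.~\cite{BHM08}, is a quasi-isometry invariant up to multiplicative and additive constants. For amenable groups this seems to be new even for a change of generators.
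\end{example}

\subsection{Strategy and discussion of the proofs}

Section~\ref{sec:action} expresses $-\ln k_t(x,y)$ as the least action needed to move a unit mass from $x$ to $y$ in time $t$. The action is the sum of the energy $\cE$ and a kinetic term, which is Davies' function evaluated edge by edge. This is a graph version of the dynamic formulation of Schr\"odinger's bridge problem \cite{Leo14,CGP16,GLR17}. The splitting into these two terms is the one found for Markov chains by Mielke, Peletier and Renger \cite{MPR14}, and lower bounds along curves of densities were used by Norris \cite{Nor97a,Nor97b}. We claim no novelty for the principle, but give a short proof of the form we need.

Our observation is that both terms are non-negative and grow by at most the factor $K$ when the weights are changed. This proves Theorem~\ref{thm:compare} in Section~\ref{sec:compare}. For Theorem~\ref{thm:rough} we carry the moving mass from one graph to the other. Section~\ref{sec:forms} treats Dirichlet forms by a bilinear estimate, in the spirit of the heat flow method of \cite{PV02}.

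Section~\ref{sec:davies} revisits Davies' method \cite{Dav87}. Form bounds for the weight go back to Agmon \cite{Agm85}, and related bounds were used for anomalous diffusions in \cite{MS17}. We take as weight the logarithm of a quotient of two resolvents. This is the supersolution construction known from optimal Hardy inequalities \cite{DFP14,KPP18}. It shows that the method captures the decay of the Laplace transform of the heat kernel. To return to a fixed time, we use that rescaling time is a perturbation of the weights, so that Theorem~\ref{thm:compare} provides a Harnack inequality in time. This is done in Section~\ref{sec:main}, which ends with the examples showing optimality.

\section{A least action principle for the heat kernel}\label{sec:action}

\subsection{Estimates for Davies' function}

By \eqref{eq:zeta}, the function $\zeta$ is non-negative, non-decreasing in $|r|$, non-increasing in $a$, and jointly subadditive in $(r,a)$.

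\begin{lemma}\label{lem:zeta}
Let $r\in\RR$, $a,c,u,v\geq0$ and $K\geq1$.
\begin{enumerate}[(i)]
\item The function $\sigma\mapsto\zeta(r,1/\sigma)$ is concave on $(0,\infty)$.
\item $\zeta(r,a/K)\leq K\zeta(r,a)$ and $\zeta(r,a/K)\leq\zeta(r,a)+|r|\ln K$.
\item $\zeta\big(r,2c(u\wedge v)^2\big)\leq2\big(c(u-v)^2+\zeta(r,2cuv)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating the explicit formula gives
\[
\zeta(r,1/\sigma)=\int_0^\sigma\frac{r^2}{1+\sqrt{1+r^2\tau^2}}\drm\tau .
\]
The integrand is non-increasing and at most $|r|/\tau$. This proves (i) and (ii), the case $a=0$ being trivial. In (iii) we may assume $u\geq v>0$. By (ii), the left-hand side is at most $\zeta(r,2cuv)+|r|\ln(u/v)$. Choosing $\xi=\pm\ln(u/v)$ in \eqref{eq:zeta} gives $|r|\ln(u/v)\leq\zeta(r,2cuv)+c(u-v)^2$.
\end{proof}

\subsection{Transports and their action}

\begin{definition}
A \emph{transport} on $[0,t]$ in a finite set $\Omega$ consists of profiles $u_s$ supported in $\Omega$ and antisymmetric functions $j_s$ on $X\times X$ supported on edges inside $\Omega$. We require that $u_s^2$ is continuously differentiable in $s$, that $j_s$ is continuous in $s$, and that
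\begin{equation}\label{eq:continuity}
m(x)\partial_s u_s(x)^2+\sum_yj_s(x,y)=0,\qquad x\in X.
\end{equation}
Its \emph{action} is $\cA(u,j):=\int_0^t\sum_{\{x,y\}}L_s(x,y)\drm s$, where
\[
L_s(x,y):=b(x,y)(\nabla_{xy}u_s)^2+\zeta\big(j_s(x,y),2b(x,y)u_s(x)u_s(y)\big).
\]
\end{definition}

For a finitely supported profile $u$ and $f\geq0$, put $H(u|f):=\sum_{\{u>0\}}mu^2\ln(u/f)$. If $f$ is a profile, then $H(u|f)\geq0$ by Jensen's inequality. Note that $H(u|e_x)=\infty$ unless $u=e_x$.

\begin{theorem}[Least action]\label{thm:action}
For all profiles $f,g$ and $t>0$,
\[
-\ln k_t(f,g)=\inf\big(H(u_0|f)+\cA(u,j)+H(u_t|g)\big),
\]
where the infimum is over all transports on $[0,t]$. In particular, $-\ln k_t(x,y)$ is the infimum of $\cA(u,j)$ over the transports with $u_0=e_x$ and $u_t=e_y$.
\end{theorem}

\begin{proof}
Fix a finite set $\Omega$ and functions $f,g\geq0$ on $\Omega$, for now not normalized. Let
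\[
\alpha_s:=P^\Omega_sf,\qquad\beta_s:=P^\Omega_{t-s}g,\qquad k:=\langle\alpha_s,\beta_s\rangle=\langle f,P_t^\Omega g\rangle .
\]
At times where $\alpha$ and $\beta$ are positive on $\Omega$, put $w:=\sqrt{\alpha\beta}$ and $\psi:=\frac12\ln(\beta/\alpha)$. As $\beta=w\euler^{\psi}$ and $\alpha=w\euler^{-\psi}$, we have
\begin{equation}\label{eq:cosh}
\frac12\Big(\frac{\alpha(y)}{\alpha(x)}+\frac{\beta(y)}{\beta(x)}\Big)=\cosh(\nabla_{xy}\psi)\frac{w(y)}{w(x)} .
\end{equation}
The equations $\partial_s\alpha=-\Delta_\Omega\alpha$ and $\partial_s\beta=\Delta_\Omega\beta$ therefore give
\[
m(x)\partial_s\psi(x)=\deg(x)-\sum_{y\in\Omega}b(x,y)\cosh(\nabla_{xy}\psi)\frac{w(y)}{w(x)},\qquad x\in\Omega.
\]
Let $(u,j)$ be a transport in $\Omega$. We use \eqref{eq:continuity}, the inequality
\begin{equation}\label{eq:schur}
u(x)^2\frac{w(y)}{w(x)}+u(y)^2\frac{w(x)}{w(y)}\geq2u(x)u(y),
\end{equation}
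and the identity $\cE(u)=\sum_x\deg(x)u(x)^2-\sum_{x,y}b(x,y)u(x)u(y)$. They yield
\begin{align}
\frac{\mathrm d}{\mathrm ds}\sum_\Omega mu^2\psi
&\leq\cE(u)+\sum_{\{x,y\}\subset\Omega}\Big(j(x,y)\nabla_{yx}\psi-2b(x,y)u(x)u(y)\big(\cosh(\nabla_{yx}\psi)-1\big)\Big)\notag\\
&\leq\sum_{\{x,y\}}L_s(x,y).\label{eq:key}
\end{align}

\emph{Lower bound for the infimum.} Assume first $f,g>0$ on $\Omega$. Then \eqref{eq:key} holds on all of $[0,t]$. Integrating it and applying Jensen's inequality twice, we get
\begin{equation}\label{eq:integrated}
H(u_0|f)+\cA(u,j)+H(u_t|g)\geq\frac12\sum_\Omega mu_0^2\ln\frac{u_0^2}{f\beta_0}+\frac12\sum_\Omega mu_t^2\ln\frac{u_t^2}{\alpha_tg}\geq-\ln k .
\end{equation}
For profiles $f,g$, apply this to $f+\varepsilon$ and $g+\varepsilon$ on $\Omega$. This only lowers the left-hand side. Then let $\varepsilon\to0$ and use $\langle f,P_t^\Omega g\rangle\leq k_t(f,g)$.

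\emph{Upper bound for the infimum.} Let $\Omega$ be connected and meet the supports of the profiles $f$ and $g$, and restrict them to $\Omega$. Then $k>0$, and $\alpha_s,\beta_s>0$ on $\Omega$ for $0<s<t$. Define
\[
u:=\sqrt{\alpha\beta/k},\qquad j(x,y):=\frac{b(x,y)}{k}\big(\alpha(x)\beta(y)-\alpha(y)\beta(x)\big).
\]
The equations for $\alpha$ and $\beta$ give \eqref{eq:continuity}, so this is a transport. Since $u$ is a multiple of $w$ and $j(x,y)=2b(x,y)u(x)u(y)\sinh(\nabla_{yx}\psi)$, equality holds throughout \eqref{eq:key} on $(0,t)$. The function $\alpha\beta\ln(\beta/\alpha)$ extends continuously by zero to $\alpha\beta=0$. So we may integrate up to the endpoints, and equality holds throughout \eqref{eq:integrated}. Finally, $k\to k_t(f,g)$ as $\Omega$ exhausts $X$.
\end{proof}

\section{Comparison of heat kernels on graphs}\label{sec:compare}

\subsection{Change of weights, time and measure}

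We allow the perturbation to be random. No independence or stationarity is required.

\begin{theorem}\label{thm:random}
Let $K\geq1$, let $b$ be a graph and $b'$ a random graph over $(X,m)$ with the same edges. Assume that
\[
\EE\,b'(x,y)\leq Kb(x,y)\quad\text{and}\quad\EE\,\frac1{b'(x,y)}\leq\frac K{b(x,y)}\qquad\text{for }x\sim y.
\]
Then, for all profiles $f,g$ and $t>0$,
\[
\EE\ln k'_t(f,g)\geq K\ln k_t(f,g).
\]
In particular, $k_t(f,g)^K\leq k_t'(f,g)\leq k_t(f,g)^{1/K}$ whenever $K^{-1}b\leq b'\leq Kb$.
\end{theorem}

\begin{proof}
Both graphs have the same transports. Fix one of them, an edge $\{x,y\}$ and a time, and let $a=2u(x)u(y)$. Jensen's inequality and Lemma~\ref{lem:zeta}(i),(ii) give
\[
\EE\,\zeta(j,b'a)\leq\zeta\big(j,a/\EE(1/b')\big)\leq\zeta(j,ba/K)\leq K\zeta(j,ba).
\]
Also $\EE\,b'(\nabla u)^2\leq Kb(\nabla u)^2$. Hence $\EE\cA'(u,j)\leq K\cA(u,j)$. By Theorem~\ref{thm:action} for $b'$ and $H\geq0$,
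\[
-\EE\ln k'_t(f,g)\leq K\big(H(u_0|f)+\cA(u,j)+H(u_t|g)\big).
\]
Take the infimum and apply Theorem~\ref{thm:action} for $b$. For the last statement, use this for deterministic $b'$ and then exchange $b$ and $b'$.
\end{proof}

This proves the inequalities of Theorem~\ref{thm:compare}. Their optimality is shown in Example~\ref{ex:K}. The choice $b'=(s/t)b$ gives $k'_t=k_s$, and hence the following.

\begin{corollary}[Harnack inequality in time]\label{cor:time}
For all profiles $f,g$ and $s,t>0$,
\[
k_s(f,g)\geq k_t(f,g)^{\frac st\vee\frac ts}.
\]
\end{corollary}

The case $s\geq t$ is the continuous-time analogue of the Blakley--Dixon inequality, which Sa\u{g}lam \cite{Sag18} proved by an entropy argument. The case $s\leq t$ says that $-t\ln k_t$ is non-decreasing. Compare \cite{CT21} for the time dependence of the entropic cost of diffusions.

\begin{lemma}\label{lem:measure}
Let $k$ and $k'$ belong to the same graph $b$ over $(X,m)$ and $(X,m')$, where $K^{-1}m\leq m'\leq Km$. Then, for all $x,y\in X$ and $t>0$,
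\[
k'_t(x,y)\geq\Big(\frac{k_t(x,y)^2}{2K^2}\Big)^{2K}.
\]
\end{lemma}

\begin{proof}
The minimal Markov chain with jump rates $b(x,y)/m(x)$ has transition probabilities $m(y)p_s(x,y)$. Multiplying every holding time at $z$ by $m'(z)/m(z)$ produces the chain for $m'$, and it maps $[t,2t]$ into $[t/K,2Kt]$. Comparing the expected times spent at $y$ gives $\int_t^{2t}p_s(x,y)\drm s\leq\int_{t/K}^{2Kt}p'_s(x,y)\drm s$. With Corollary~\ref{cor:time} on both sides, we obtain
\[
t\,k_t(x,y)^2\leq\int_t^{2t}k_s(x,y)\drm s\leq K\int_{t/K}^{2Kt}k'_s(x,y)\drm s\leq2K^2t\,k'_t(x,y)^{1/(2K)}.\qedhere
\]
\end{proof}

\subsection{Rough isometries}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
The constants $c,C>0$ below depend only on $D$ and may change from line to line. Every vertex has at most $D^2$ neighbors. Moreover, all vertex and edge weights within distance $C$ of $x$ in $X$, or of $\Phi x$ in $X'$, are comparable to $m(x)$.

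\emph{Step 1: moving the endpoints.} In the basis $(e_x)$, the bounded operator $D-\Delta$ has non-negative entries, which are at least $1/D$ on edges. Hence $k_1(x,z)\geq\euler^{-D}D^{-n}/n!$ for $n=d(x,z)$. If $d(x,z),d(y,z')\leq C$, then Corollary~\ref{cor:time} and the semigroup property give
\begin{equation}\label{eq:endpoints}
k_t(x,y)\geq k_{t+2}(x,y)^3\geq c\,k_t(z,z')^3,\qquad t\geq1.
\end{equation}
Since $\sum_zk_1(x,z)^2\leq1$ and $x$ has a neighbor, $k_1(x,x)\leq1-c$. As $k_t(x,x)$ is non-increasing in $t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:belowone}
k_t(x,y)\leq1-c,\qquad t\geq1.
\end{equation}

\emph{Step 2: transferring a transport.} Let $B_x\subset X'$ be the ball of radius $2D$ about $\Phi x$. These balls are connected and cover $X'$, and $B_x\cap B_y\neq\emptyset$ if $x\sim y$. The sets $N_z:=\{x\colon z\in B_x\}$ are non-empty and have diameter at most $C$. Put
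\[
Q(x,z):=\frac{\mathbf 1_{B_x}(z)}{\#B_x},\qquad m''(z):=\sum_xm(x)Q(x,z).
\]
Then $cm'\leq m''\leq Cm'$. For each edge $x\sim y$ choose an antisymmetric function $\theta_{xy}=-\theta_{yx}$ on the edges inside $B_x\cup B_y$ such that
\[
|\theta_{xy}|\leq1,\qquad\sum_{z'}\theta_{xy}(z,z')=Q(x,z)-Q(y,z).
\]
To obtain it, join each point of $B_x$ to each point of $B_y$ by a simple path in $B_x\cup B_y$, and average the unit flows along these paths. Given a transport $(u,j)$ on $X$, define $v_s\geq0$ and $i_s$ by
\[
m''(z)v_s(z)^2:=\sum_xm(x)u_s(x)^2Q(x,z),\qquad i_s:=\sum_{\{x,y\}}j_s(x,y)\theta_{xy}.
\]
We have $\sum_{z'}i_s(z,z')=\sum_xQ(x,z)\sum_yj_s(x,y)$. So $(v,i)$ is a transport for $b'$ over $(X',m'')$.

\emph{Step 3: its action.} The value $v(z)$ lies between the minimum and the maximum of $u$ on $N_z$. For $z\sim z'$, the set $N_z\cup N_{z'}$ has diameter at most $C$. Hence $|\nabla_{zz'}v|$ is at most the sum of $|\nabla u|$ over the edges within distance $C$ of $N_z$. There are at most $C$ such edges, and each edge of $X$ occurs for at most $C$ edges $\{z,z'\}$. Thus $\cE'(v)\leq C\cE(u)$.

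For the kinetic term, fix $z\sim z'$. At most $C$ edges $\{x,y\}$ satisfy $\theta_{xy}(z,z')\neq0$. For each of them $z,z'\in B_x\cup B_y$, and so
\[
b'(z,z')v(z)v(z')\geq c\,b(x,y)\big(u(x)\wedge u(y)\big)^2.
\]
Subadditivity of $\zeta$ and Lemma~\ref{lem:zeta}(ii),(iii) give, with sums over these edges,
\[
\zeta\big(i(z,z'),2b'(z,z')v(z)v(z')\big)\leq C\sum\zeta\big(j(x,y),2b(x,y)(u(x)\wedge u(y))^2\big)\leq C\sum L(x,y).
\]
Again each edge of $X$ occurs at most $C$ times. So the action of $(v,i)$ is at most $C\cA(u,j)$.

\emph{Step 4: conclusion.} Let $k''$ belong to $b'$ over $(X',m'')$, which again has controlled weights. If $u_0=e_x$ and $u_t=e_y$, then $v_0$ and $v_t$ are profiles which depend only on $x$ and $y$ and are supported in $B_x$ and $B_y$. Theorem~\ref{thm:action} gives $k''_t(v_0,v_t)\geq k_t(x,y)^C$. Hence $k''_t(z,z')\geq c\,k_t(x,y)^C$ for some $z\in B_x$ and $z'\in B_y$. By \eqref{eq:endpoints} for $k''$ and Lemma~\ref{lem:measure},
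\[
k'_t(\Phi x,\Phi y)\geq c\,k_t(x,y)^C,\qquad t\geq1.
\]
By \eqref{eq:belowone}, the factor $c$ can be absorbed into the exponent. For the other inequality, apply this to a rough inverse $\Phi^*$ of $\Phi$. It satisfies $d(\Phi^*\Phi x,x)\leq C$, so \eqref{eq:endpoints} and \eqref{eq:belowone} finish the proof.
\end{proof}

\section{Comparison for regular Dirichlet forms}\label{sec:forms}

This section is not needed for Theorem~\ref{thm:gauss}. Let $M$ be a locally compact separable metric space and $m$ a Radon measure of full support. A regular Dirichlet form $(\cE,\cF)$ on $L^2(M,m)$ has the Beurling--Deny decomposition
\[
\cE(\varphi,\psi)=\int\mathrm d\mu_{\varphi,\psi}+\int\nabla_{xy}\varphi\,\nabla_{xy}\psi\drm J(x,y)+\int\varphi\psi\drm\kappa,
\]
where quasi-continuous versions are used and $\mu_{\varphi,\psi}$ is the strongly local energy measure. We write $\mu_\varphi:=\mu_{\varphi,\varphi}$. We need two standard facts for bounded functions in $\cF$. The measure $\mu_{\varphi,\psi}$ obeys the chain rule \cite[Section~3.2]{FOT11}, and $\mu_\varphi(\{\varphi=0\})=0$ by \cite[Theorem~4.3.8]{CF12}. Profiles and $k_t(f,g)\in[0,1]$ are defined as before.

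\begin{theorem}\label{thm:forms}
Let $(\cE,\cF)$ and $(\cE',\cF)$ be regular Dirichlet forms on $L^2(M,m)$, and let $K\geq1$. Assume
\[
K^{-1}\mu_\varphi\leq\mu'_\varphi\leq K\mu_\varphi\ \ (\varphi\in\cF),\qquad K^{-1}J\leq J'\leq KJ,\qquad K^{-1}\kappa\leq\kappa'\leq K\kappa.
\]
Then $k_t(f,g)^K\leq k_t'(f,g)\leq k_t(f,g)^{1/K}$ for all profiles $f,g$ and $t>0$.
\end{theorem}

For example, on any Riemannian manifold this compares the Laplacian with $-\operatorname{div}(A\nabla)$, where $A$ is measurable and symmetric with $K^{-1}\leq A\leq K$.

Let $\sqrt{\mu_\varphi\mu_\psi}$ be the measure whose density, with respect to any dominating measure, is the geometric mean of the densities of $\mu_\varphi$ and $\mu_\psi$. Put
\[
\cN(\varphi,\psi):=\sqrt{\mu_\varphi\mu_\psi}\,(M)+\int|\nabla_{xy}\varphi\,\nabla_{xy}\psi|\drm J+\int|\varphi\psi|\drm\kappa .
\]

\begin{lemma}\label{lem:bilinear}
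For bounded profiles $f,g$ and $k=k_t(f,g)$, we have, with $0\ln0=0$,
\[
\int_0^t\cN(P_sf,P_{t-s}g)\drm s\leq-k\ln k.
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$ and $r_1,r_2\geq0$, let
\[
\Psi(r_1,r_2):=\frac{r_1r_2}2\ln\frac{r_2+\varepsilon}{r_1+\varepsilon},\qquad\chi_\varepsilon(r_1,r_2):=\sqrt{\frac{r_1r_2}{(r_1+\varepsilon)(r_2+\varepsilon)}}.
\]
Subscripts on $\Psi$ denote partial derivatives. The second derivative of $r\ln(r+\varepsilon)$ is at least $1/(r+\varepsilon)$. Hence, for $\xi_1,\xi_2\in\RR$,
\begin{equation}\label{eq:hessian}
\Psi_{22}\xi_2^2-\Psi_{11}\xi_1^2\geq\frac{r_1\xi_2^2}{2(r_2+\varepsilon)}+\frac{r_2\xi_1^2}{2(r_1+\varepsilon)}\geq\chi_\varepsilon|\xi_1\xi_2|.
\end{equation}
The functions $\alpha_s=P_sf$ and $\beta_s=P_{t-s}g$ are non-negative and uniformly bounded. As curves in $L^2$, they are continuous on $[0,t]$ and continuously differentiable on $(0,t)$. Since $\Psi$ is smooth and vanishes at the origin together with its gradient, we have $\Psi_i(\alpha,\beta)\in\cF$ and
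\[
\frac{\mathrm d}{\mathrm ds}\int\Psi(\alpha,\beta)\drm m=\cE\big(\beta,\Psi_2(\alpha,\beta)\big)-\cE\big(\alpha,\Psi_1(\alpha,\beta)\big),\qquad 0<s<t.
\]
In each of the three parts of the right-hand side, the mixed derivatives cancel. By the chain rule and \eqref{eq:hessian}, the local part is
\[
\int\Psi_{22}\drm\mu_\beta-\int\Psi_{11}\drm\mu_\alpha\geq\int\chi_\varepsilon(\alpha,\beta)\drm\sqrt{\mu_\alpha\mu_\beta}.
\]
For the jump part, let $z_\sigma$, $\sigma\in[0,1]$, be the segment from $(\alpha(y),\beta(y))$ to $(\alpha(x),\beta(x))$. The integrand equals
\[
\int_0^1\Big(\Psi_{22}(z_\sigma)(\nabla_{xy}\beta)^2-\Psi_{11}(z_\sigma)(\nabla_{xy}\alpha)^2\Big)\drm\sigma\geq|\nabla_{xy}\alpha\,\nabla_{xy}\beta|\int_0^1\chi_\varepsilon(z_\sigma)\drm\sigma .
\]
The killing part is treated in the same way, with a segment starting at the origin.

As $\varepsilon\downarrow0$, the function $\chi_\varepsilon$ increases to $1$ on the open quadrant. The measure $\sqrt{\mu_\alpha\mu_\beta}$ does not charge $\{\alpha\beta=0\}$, and $z_\sigma$ lies in the open quadrant for $0<\sigma<1$ whenever $\nabla_{xy}\alpha\,\nabla_{xy}\beta\neq0$. So the sum of the three lower bounds increases to $\cN(\alpha,\beta)$. Moreover, $|\Psi|\leq r_1^2+r_2^2$. Integrating in $s$ and using monotone and dominated convergence, we obtain
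\[
\int_0^t\cN(\alpha_s,\beta_s)\drm s\leq\frac12\int_{\{\alpha_tg>0\}}\alpha_tg\ln\frac g{\alpha_t}\drm m+\frac12\int_{\{f\beta_0>0\}}f\beta_0\ln\frac f{\beta_0}\drm m.
\]
Both $\alpha_tg$ and $f\beta_0$ have integral $k$. By Jensen's inequality and $\|f\|=\|g\|=1$, each of the two integrals is at most $-k\ln k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
By approximation we may assume that $f$ and $g$ are bounded. We may also assume $\ell:=\ln K>0$. For $\theta\in[0,1]$ consider the regular Dirichlet forms
\[
\cE_\theta:=\frac{\sinh((1-\theta)\ell)\,\cE+\sinh(\theta\ell)\,\cE'}{\sinh\ell}
\]
on $\cF$. Their derivative $\dot\cE_\theta$ in $\theta$ satisfies
\[
\ell\cE_\theta+\dot\cE_\theta=\frac{\ell K^{\theta}}{\sinh\ell}\big(\cE'-K^{-1}\cE\big),\qquad
\ell\cE_\theta-\dot\cE_\theta=\frac{\ell K^{-\theta}}{\sinh\ell}\big(K\cE-\cE'\big).
\]
The same identities hold for the three Beurling--Deny measures, and there the right-hand sides are non-negative by assumption. If symmetric bilinear forms satisfy $|q_1(\varphi,\varphi)|\leq q_2(\varphi,\varphi)$ for all $\varphi$, then $|q_1(\varphi,\psi)|^2\leq q_2(\varphi,\varphi)q_2(\psi,\psi)$. We apply this to the densities of the local energy measures on the span of $\varphi$ and $\psi$. Together with the bounds for the other two measures, it gives $|\dot\cE_\theta(\varphi,\psi)|\leq\ell\cN_\theta(\varphi,\psi)$.

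Let $k(\theta):=\langle f,P_t^\theta g\rangle$. Duhamel's formula reads
\[
k(\vartheta)-k(\theta)=-\int_0^t(\cE_\vartheta-\cE_\theta)(P_s^\vartheta f,P_{t-s}^\theta g)\drm s.
\]
The difference $\delta_s:=P^\vartheta_sf-P_s^\theta f$ satisfies $\frac12\partial_s\|\delta_s\|^2+\cE_\vartheta(\delta_s)=(\cE_\theta-\cE_\vartheta)(P_s^\theta f,\delta_s)$. Since $\int_0^t\cE_\theta(P^\theta_sf)\drm s\leq\frac12$, this implies $\int_0^t\cE(\delta_s)\drm s=O(|\vartheta-\theta|^2)$. So $k$ is differentiable, and Lemma~\ref{lem:bilinear} gives
\[
|\dot k(\theta)|=\Big|\int_0^t\dot\cE_\theta(P_s^\theta f,P_{t-s}^\theta g)\drm s\Big|\leq-\ell\,k(\theta)\ln k(\theta).
\]
Thus $\ln(-\ln k)$ is $\ell$-Lipschitz on every interval where $0<k<1$. Consequently, either $k\equiv0$, or $k\equiv1$, or $0<k<1$ on $[0,1]$ and $K^{-1}\leq\ln k(1)/\ln k(0)\leq K$.
\end{proof}

\section{Davies' method with form bounds}\label{sec:davies}

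We return to a graph $b$ over $(X,m)$. For finitely supported profiles $f,g$ let
\[
Z_t(f,g):=\sup_\omega\Big(-\ln\|\euler^{\omega}f\|-\ln\|\euler^{-\omega}g\|-t\eta(\omega)\Big).
\]
This is a non-negative convex function of $t$, and $Z_t(x,y)=\rho_t(x,y)^2/2t$. The first lemma is Davies' argument.

\begin{lemma}\label{lem:upper}
For $0\leq s\leq t$ we have $k_s(f,g)\leq\euler^{-Z_t(f,g)}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be finite and contain both supports, and put $\varphi_s:=\euler^{-\omega}P_s^\Omega g$. Then
\[
\frac12\frac{\mathrm d}{\mathrm ds}\|\varphi\|^2=-\cE(\euler^\omega\varphi,\euler^{-\omega}\varphi)
=\sum_{x,y}b(x,y)\big(\cosh(\nabla_{xy}\omega)-1\big)\varphi(x)\varphi(y)-\cE(\varphi)\leq\eta(\omega)\|\varphi\|^2.
\]
Hence $\langle f,P^\Omega_sg\rangle=\langle\euler^\omega f,\varphi_s\rangle\leq\|\euler^\omega f\|\|\euler^{-\omega}g\|\euler^{t\eta(\omega)}$. Let $\Omega$ exhaust $X$ and optimize over $\omega$.
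\end{proof}

The next lemma is a converse in terms of the resolvent $G_\lambda:=(\Delta+\lambda)^{-1}$.

\begin{lemma}\label{lem:resolvent}
Let $\lambda,\gamma_f,\gamma_g>0$ satisfy $f\leq\gamma_f\lambda G_\lambda f$ and $g\leq\gamma_g\lambda G_\lambda g$. Then, for all $\tau>0$,
\[
Z_\tau(f,g)\geq-\ln\big(\sqrt{\gamma_f\gamma_g}\,\lambda\langle f,G_\lambda g\rangle\big)-\tau\lambda .
\]
\end{lemma}

\begin{proof}
The functions $\alpha:=G_\lambda f$ and $\beta:=G_\lambda g$ are strictly positive. From $(\Delta+\lambda)\alpha\geq0$ we get
\[
\sum_yb(x,y)\alpha(y)\leq\big(\deg(x)+\lambda m(x)\big)\alpha(x),
\]
and likewise for $\beta$. Put $\omega:=\frac12\ln(\beta/\alpha)$ and $w:=\sqrt{\alpha\beta}$. By \eqref{eq:schur} and \eqref{eq:cosh}, every finitely supported $\varphi$ satisfies
\begin{align*}
\sum_{x,y}b(x,y)\cosh(\nabla_{xy}\omega)\varphi(x)\varphi(y)
&\leq\sum_x\varphi(x)^2\sum_yb(x,y)\cosh(\nabla_{xy}\omega)\frac{w(y)}{w(x)}\\
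&\leq\sum_x\big(\deg(x)+\lambda m(x)\big)\varphi(x)^2.
\end{align*}
Subtracting $\sum_{x,y}b(x,y)\varphi(x)\varphi(y)$ gives \eqref{eq:formbound}, so $\eta(\omega)\leq\lambda$. Furthermore,
\[
\|\euler^\omega f\|^2=\sum_Xmf^2\frac\beta\alpha\leq\gamma_f\lambda\langle f,G_\lambda g\rangle,\qquad
\|\euler^{-\omega}g\|^2=\sum_Xmg^2\frac\alpha\beta\leq\gamma_g\lambda\langle f,G_\lambda g\rangle .
\]
Inserting $\omega$ into the definition of $Z_\tau$ proves the claim.
\end{proof}

\section{Main result: two-sided Gaussian bounds}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $b$ be a graph over $(X,m)$, let $f,g$ be finitely supported profiles, and let $t>0$. Let $\gamma_f,\gamma_g\geq1$ satisfy $f\leq\gamma_f\lambda G_\lambda f$ and $g\leq\gamma_g\lambda G_\lambda g$ for all $\lambda\geq1/t$. Write $Z_\tau=Z_\tau(f,g)$ and $\Gamma=12\gamma_f\gamma_g(1+Z_t)$. Then
\[
\Gamma^{-2}\exp\Big(-\big(2Z_{2t}\big)\wedge\big(\tfrac43Z_t\big)\Big)\leq\max_{0\leq s\leq t}k_s(f,g)\leq\exp(-Z_t),
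\]
where the minimum in the exponent is taken before the sign.
\end{theorem}

\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. Write the maximum as $\euler^{-a}$ with $0\leq a<\infty$, and choose $\lambda:=(1+a/4)/t$. For $s\leq t$ we have $k_s\leq\euler^{-a}$. For $s\geq t$, Corollary~\ref{cor:time} gives $k_s\leq k_t^{t/s}\leq\euler^{-at/s}$. Since $s/(4t)+t/s\geq1$, in both cases $\euler^{-\lambda s}k_s\leq\euler^{-a-s/t}$. Therefore
\[
\lambda\langle f,G_\lambda g\rangle=\lambda\int_0^\infty\euler^{-\lambda s}k_s(f,g)\drm s\leq(1+a/4)\euler^{-a}.
\]
With $\gamma:=\sqrt{\gamma_f\gamma_g}$, Lemma~\ref{lem:resolvent} yields
\begin{equation}\label{eq:tau}
Z_\tau\geq\Big(1-\frac\tau{4t}\Big)a-\frac\tau t-\ln\big(\gamma(1+a/4)\big),\qquad\tau>0.
\end{equation}
Taking $\tau=t$ and using $\ln(1+a/4)\leq a/4$, we get $a/2\leq Z_t+1+\ln\gamma\leq\gamma(1+Z_t)$. Hence
\[
\euler^2\gamma(1+a/4)\leq\tfrac32\euler^2\gamma^2(1+Z_t)\leq\Gamma.
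\]
Now \eqref{eq:tau} with $\tau=2t$ gives $a\leq2(Z_{2t}+\ln\Gamma)$. With $\tau=t$ it gives $a\leq\frac43(Z_t+\ln\Gamma)$.
\end{proof}

For averages over balls, volume doubling at a single scale removes the maximum and bounds the factors $\gamma_f,\gamma_g$.

\begin{corollary}\label{cor:balls}
Let $\rho$ be an intrinsic metric whose balls $B_z(r)$ are finite. Assume $m(B_z(\sqrt t))\leq C_Dm(B_z(\sqrt t/2))$ for $z\in\{x,y\}$. Let the profile $f_z$ be a ground state of $\Delta_{B_z(\sqrt t)}$, and write $Z_\tau=Z_\tau(f_x,f_y)$. Then, with $c=c(C_D)>0$,
\[
\frac c{(1+Z_t)^2}\exp\Big(-\min\big\{2Z_{2t},\tfrac43Z_t\big\}\Big)\leq\langle f_x,P_tf_y\rangle\leq\exp(-Z_t).
\]
\end{corollary}

\begin{proof}
The function $\varphi=(\sqrt t-\rho(z,\cdot))_+$ satisfies $\cE(\varphi)\leq m(B_z(\sqrt t))$ and $\|\varphi\|^2\geq\frac t4m(B_z(\sqrt t/2))$. So the eigenvalue of $f_z$ is at most $4C_D/t$, and $P_sf_z\geq\euler^{-4C_Ds/t}f_z$. Hence Theorem~\ref{thm:main} applies with $\gamma_{f_z}=1+4C_D$. Moreover, $k_t(f_x,f_y)=\langle P_{t-s}f_x,P_sf_y\rangle\geq\euler^{-4C_D}k_s(f_x,f_y)$ for $s\leq t$.
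\end{proof}

It remains to prove Theorem~\ref{thm:gauss} and the optimality statements.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
We begin with the bounds in (ii) and (iii). The spectral measure $\nu$ of $\Delta$ for $e_x$ is a probability measure with mean $\Deg(x)$. For $\lambda\geq1/t$, Jensen's inequality and $(1+t\sigma)^{-1}\geq\euler^{-t\sigma}$ give
\[
\lambda\langle e_x,G_\lambda e_x\rangle\geq\int\frac{\mathrm d\nu(\sigma)}{1+t\sigma}\geq\frac1{1+t\Deg(x)}\vee k_t(x,x)=\frac1{\gamma_x(t)}.
\]
So Theorem~\ref{thm:main} applies to $e_x,e_y$ with the constants $\gamma_x(t),\gamma_y(t)$. For $s\leq t$ we have
\[
k_t(x,y)\geq k_{t-s}(x,x)k_s(x,y)\geq k_t(x,x)k_s(x,y),
\]
and the same holds with $k_t(y,y)$. Thus
\[
\sqrt{k_t(x,x)k_t(y,y)}\,\max_{s\leq t}k_s(x,y)\leq k_t(x,y)\leq\max_{s\leq t}k_s(x,y).
\]
Divide by $\sqrt{m(x)m(y)}$ and note that $2Z_{2t}(x,y)=\rho_{2t}(x,y)^2/2t$. The optimality of $\frac43$ is shown in Example~\ref{ex:43}.

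We turn to (i). It suffices to test \eqref{eq:formbound} with $\varphi\geq0$. Since $\cosh(\theta\xi)-1\leq\theta^2(\cosh\xi-1)$ for $|\theta|\leq1$, we get
\begin{equation}\label{eq:scaling}
\eta(\theta\omega)\leq\theta^2\eta(\omega),\qquad|\theta|\leq1.
\end{equation}
Hence $\rho_t$ is symmetric, and $Z_{t/\theta}(x,y)\geq\theta Z_t(x,y)$ for $0<\theta\leq1$. The latter says that $\rho_t$ is non-decreasing in $t$. Clearly $\rho_t(x,x)=0$, and $\rho_t$ is finite by Lemma~\ref{lem:upper}. If $x\neq y$, then $\max_{s\leq t}k_s(x,y)\to0$ as $t\to0$. By Theorem~\ref{thm:main}, $\rho_t(x,y)>0$ for all small $t$, and hence for all $t$.

For the triangle inequality, fix $\omega$ with $\eta(\omega)<\infty$ and let
\[
h(r):=\max_{0\leq\theta\leq1}\big(\theta r-\theta^2t\eta(\omega)\big),\qquad r\geq0.
\]
By \eqref{eq:scaling}, $h(|\nabla_{xy}\omega|)\leq Z_t(x,y)$. The function $h$ is non-decreasing, and $h(cr)\geq c^2h(r)$ for $0\leq c\leq1$. Therefore $\sqrt h$ is subadditive, and
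\[
\omega(z)-\omega(x)-t\eta(\omega)\leq h\big(|\nabla_{xy}\omega|+|\nabla_{yz}\omega|\big)\leq\Big(\sqrt{Z_t(x,y)}+\sqrt{Z_t(y,z)}\Big)^2.
\]
Taking the supremum over $\omega$ gives $\rho_t(x,z)\leq\rho_t(x,y)+\rho_t(y,z)$.

Finally, let $\rho$ be intrinsic with jump size $S$, and let $\omega=\xi\rho(x,\cdot)/S$. For $z\sim z'$ we have $\cosh(\nabla_{zz'}\omega)-1\leq S^{-2}\rho(z,z')^2(\cosh\xi-1)$. With $2\varphi(z)\varphi(z')\leq\varphi(z)^2+\varphi(z')^2$ this gives $\eta(\omega)\leq S^{-2}(\cosh\xi-1)$. Optimizing over $\xi$ yields $Z_t(x,y)\geq\zeta_S(\rho(x,y),t)$.
\end{proof}

\begin{example}[The exponent $K$]\label{ex:K}
Let $X=\ZZ$ and $m=1$, and give nearest neighbors the weight $1$. Let $q_s$ be the heat kernel between $0$ and $N$. Theorem~\ref{thm:gauss} with $\rho(x,y)=|x-y|/\sqrt2$ gives $q_s\leq\euler^{-\zeta(N,2s)}$. By \cite{Pan93}, $-\ln q_s=\zeta(N,2s)+O(\ln(N+s))$ for $N,s\geq1$. Put $t=N^{3/2}$ and $A=N^2/(4t)=\sqrt N/4$. For fixed $\theta>0$ and $s/t\to\theta$ we obtain
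\[
-\ln q_s=(1+o(1))A/\theta,\qquad N\to\infty.
\]
The graphs $b/K$ and $Kb$ have the kernels $q_{t/K}$ and $q_{Kt}$ at time $t$. So neither exponent in Theorem~\ref{thm:compare} can be improved.
\end{example}

\begin{example}[The constant $4/3$]\label{ex:43}
In the previous example, add an edge of weight $\varepsilon=\euler^{-A}$ between $0$ and $N$. The chain uses this edge at rate at most $\varepsilon$. Hence the new kernel satisfies
\[
\euler^{-\varepsilon s}q_s\leq k_s(0,N)\leq q_s+\varepsilon s,\qquad k_1(0,N)\geq\varepsilon\euler^{-3}.
\]
In particular, $-\ln k_t(0,N)\geq(1-o(1))A$. On the other hand, convexity of $Z_t=Z_t(0,N)$ and Lemma~\ref{lem:upper} give
\[
Z_t\leq\frac{Z_1+Z_{2t-1}}2\leq\frac{-\ln k_1(0,N)-\ln k_{2t-1}(0,N)}2\leq\Big(\frac34+o(1)\Big)A.
\]
The values $k_t(0,0)$ and $k_t(N,N)$ are at least $c\,\euler^{-\varepsilon t}t^{-1/2}$, and $\ln\Gamma=O(\ln N)$. So the prefactors contribute only $o(A)$ to the logarithm. Therefore the lower bound in Theorem~\ref{thm:gauss}(iii) fails for large $N$ if $\frac43$ is replaced by a smaller constant.
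\end{example}

\end{document}
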